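\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cala}{\mathcal{A}}
\newcommand{\calc}{\mathcal{C}}
\newcommand{\calf}{\mathcal{F}}
\newcommand{\calg}{\mathcal{G}}
\newcommand{\call}{\mathcal{L}}
\newcommand{\calm}{\mathcal{M}}
\newcommand{\caln}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\begin{center}
{\bf Phase Transition of Fractional Reaction-Diffusion Equations\\
Driven by Spatially Correlated Noise on $\R$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
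\end{center}

\medskip

\begin{abstract}
We prove that the Allen-Cahn equation on $\R$ with diffusion
$(-\Delta)^\alpha$, $0<\alpha<\frac12$, has two phases when it is driven
by a weak, smooth and translation invariant noise. The solution starting
from the state $1$ is positive with probability close to one, uniformly
for all time, and the equation has at least two invariant measures.
Since the noise is correlated in space, the equation has no Gibbs
structure. Since large droplets shrink arbitrarily slowly, the stability
theory of Toom does not apply either. We use a multiscale argument to
show that a front between the phases has no drift and responds almost
linearly to a small force, at every scale. The sensitivity of solutions
to perturbations is controlled by combining the comparison principle
with Gaussian integration by parts.
\end{abstract}

\section{Introduction}

We study the long time behavior, at a fixed small noise intensity, of
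the fractional stochastic reaction-diffusion equation
\be\label{intr1}
du+(-\Delta)^\alpha u\,dt+(u^3-u)\,dt=\sqrt\eps\,dW,
\qquad x\in\R,\ t>0,
\ee
where $0<\alpha<\frac12$ and
\be\label{intr2}
W(t,x)=\int_0^t\int_\R\rho(x-y)\,B(ds,dy).
\ee
Here $B$ is a space-time white noise, and $\rho\not\equiv0$ is a smooth,
even and nonnegative function supported in $[-1,1]$. Some correlation in
space is necessary, because for $\alpha\le\frac12$ white noise does not
produce function-valued solutions.

The drift of \eqref{intr1} belongs to the class considered by Wang
\cite{wan1}, who proved uniform large deviation principles on finite time
intervals for noise which is square integrable in space. Such principles
are a tool for deciding when a solution leaves a stable state. On a
bounded domain, transitions between stable states occur on the time scale
$e^{V/\eps}$ \cite{far1,fre1,sal1}, and large deviations of invariant
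measures have been obtained in the presence of several equilibria
\cite{mar1}. On $\R^n$, the corresponding results \cite{wan2,wan3}
concern localized noise and a drift with a single attracting state.

When the noise acts on the whole space, every rare event happens
somewhere immediately. The exit problem then turns into the question of
whether the state $1$ survives forever. Large deviation estimates do not
decide this question, because they let $\eps\to0$ before the time and the
size of the region tend to infinity.

For reversible systems the question can be studied through the Gibbs
measures. Two phases exist for long range Ising chains \cite{dys1,fro1},
whose interactions correspond to $\alpha\le\frac12$, and for the $\phi^4$
models in dimensions two and three \cite{gli1,cha1}. This approach is not
available for \eqref{intr1}. The covariance of $W$ does not commute with
multiplication by $3u^2-1$, so the drift is not a gradient in the metric
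defined by the noise, and no formula for an invariant measure is known.

Without reversibility, the principal results are those of Toom
\cite{too1} and G\'acs \cite{gac1}; see also \cite{bra1}. They require
droplets to be erased at a speed bounded away from zero, and they hold
for biased noise as well. In \eqref{intr1}, a droplet of length $R$
shrinks at a speed of order $R^{-2\alpha}$, which an arbitrarily small
bias would overcome. A proof must therefore use the symmetry $u\to-u$ at
all scales. The same obstruction lies behind the long-standing problem of
non-ergodicity of the symmetric majority vote model on $\Z^2$; see
\cite{lig1} for background. In one dimension, attractive nearest neighbor
spin systems with positive rates are ergodic \cite{gra1}. To our
knowledge, coexistence of phases has not been proved before for an
Allen-Cahn equation with additive noise and no Gibbs structure.

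Our first result (Theorem \ref{main}) states that for every
$\alpha\in(0,\frac12)$ and all small $\eps$, the solution with
$u(0)\equiv1$ satisfies
$$
\sup_{t\ge0}\ \sup_{x\in\R}\ P\big(u(t,x)<\tfrac23\big)\le e^{-c/\eps}.
$$
Our second result (Theorem \ref{main1}) states that \eqref{intr1} has two
distinct invariant measures, both translation invariant, which are
exchanged by $u\to-u$. Thus Dyson's phase transition \cite{dys1} holds in
its whole range of exponents without detailed balance. We do not treat
$\alpha\ge\frac12$, higher dimensions, or the multiplicative noise of
\cite{wan1}.

The mechanism is as follows. The positive phase beyond a droplet of
length $R$ exerts a force of order $R^{-2\alpha}$ on its edge, through
the nonlocal diffusion. If the edge behaves like an unbiased random walk
subject to this force, the droplet disappears in time $R^{1+2\alpha}$.
During this time the walk fluctuates by $R^{\frac12+\alpha}$, which is
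much less than $R$ exactly when $\alpha<\frac12$.

The difficulty is to justify this picture for arbitrarily large $R$ at
fixed $\eps$, when both phases contain droplets of all smaller sizes. The
known limit theorems for fronts \cite{bdp1,fun1} take $\eps\to0$ and do
not see these droplets. Inside a droplet, the pathwise bound for the
linearized equation grows exponentially in time, which is useless here.
However, the solution is a monotone function of each local Gaussian
coordinate of the noise, with controlled size. Its derivative in that
coordinate is therefore bounded {\it in mean}, for all time. We use this
fact to prove that perturbations decay away from the front (Lemma
\ref{resp}), and then to estimate the drift and variance of the front
(Proposition \ref{step}). The estimate at one scale keeps the front
narrow, and erases droplets, at the following scales.

The hierarchy of bad sites used below follows the ideas of
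\cite{bra1,gac1}. At the smallest scales we use the barriers of Fife and
McLeod \cite{fif1} and the squeezing argument of Chen \cite{che1}.

Section 2 collects properties of the solution operators. Section 3
contains the pathwise part of the multiscale argument, and Section 4 the
estimates of fronts. The two theorems are proved in Section 5.

\section{Solution operators and layer solutions}

Since $\alpha<\frac12$, we can fix $\vartheta>0$, $\gamma'$ and $\gamma$
such that
\be\label{expo}
(1+\vartheta)(1+2\alpha+4\vartheta)<\gamma'<\gamma<2 .
\ee
In particular $2\alpha+5\vartheta<1$. We then choose, in this order, a
small $\eta>0$, the number $K=10^3\eta^{-2}$, a small $\delta>0$, a large
integer $\ell_0$, a large $R_0$ and a small $\eps_0$. Each choice depends
only on the earlier ones and on $\alpha,\rho$. We always assume
$\eps\le\eps_0$. Constants $C,c>0$ are independent of $\eps$ and of the
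parameters $r,R,k$ introduced below.

Let $f(u)=u-u^3$ and $\omega(x)=(1+|x|)^{-1-2\alpha}$. For
$4\le r\le\infty$ put
$$
\call_ru(x)=C_\alpha\int_{|y|<r}\frac{u(x+y)-u(x)}{|y|^{1+2\alpha}}\,dy,
\qquad \call_\infty=-(-\Delta)^\alpha .
$$
This operator generates the symmetric stable process with its jumps
longer than $r$ removed. Let $P^r_t$ be the density of that process. The
classical estimates for stable densities \cite{blu1} and the
decomposition into small and large jumps give
\be\label{heat}
\begin{gathered}
P^r_t(x)\le C|x|^{-1-2\alpha}\ \ (t\le2),\qquad
P^r_t\le C\omega\ \ (1\le t\le2),\\
P^r_1(x)\ge c\,\omega(x)\ \ (|x|\le r/2),\qquad
\int e^{|x|/r}P^r_t(x)\,dx\le2e^{Ct}.
\end{gathered}
\ee

We take $B$ on $\R^2$ and identify it with a continuous Brownian sheet. A
point $z=(n,i)\in\Z^2$ is called a {\it site}, and $n$ is its time.
Distances between sites are taken in the maximum norm. For
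$t\in[n-1,n]$ let $Z(t)=\sqrt\eps\,(W(t)-W(n-1))$, and set
$$
\xi(n,i)=\sup_{n-1\le t\le n}\|Z(t)\|_{C^3[i-1,i+1]},\qquad
\calm_n(x)=C_0\Big(1+\sup_i\big(\xi(n,i)-|x-i|^\eta\big)_+\Big),
$$
where $C_0=C_0(\alpha)$ is large. Then
\be\label{gauss}
P(\xi(n,i)>s)\le Ce^{-cs^2/\eps},
\ee
and all moments of $\calm_n(x)$ are bounded uniformly in $n,x,\eps$. A
{\it noise path} is any continuous sheet with $\xi(n,i)=o(|i|^\eta)$ for
each $n$. Let $\lambda_z$ be the standard Gaussian coordinate of $B$ in
the direction $6^{-1/2}\one_{[n-1,n]\times[i-3,i+3]}$. We may vary
$\lambda_z$ while keeping the orthogonal part of $B$ fixed.

Given a noise path, we consider on $[n-1,n]$ the equation
\be\label{path}
\partial_t(u-Z)=\call_ru+f(u)
\ee
in the mild sense, for measurable functions of growth
$O(|x|^{\alpha/2})$. For $r=\infty$ this is \eqref{intr1}. We write
$S^r_n$ for the map $u(n-1)\mapsto u(n)$, and $G(t,x;s,y)$ for the kernel
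of the linearized equation along a solution.

\begin{lem}\label{sol}
Equation \eqref{path} is well posed, and the following statements hold.

(i) $S^r_n$ preserves order, and
$0\le G(t,x;s,y)\le e^{t-s}P^r_{t-s}(x-y)$.

(ii) For all initial data, $|u(t,x)|\le\calm_n(x)$ when
$n-\frac12\le t\le n$.

(iii) If $u,u'$ are solutions with data $(r,Z)$ and $(r',Z')$, then
$d=(u-Z)-(u'-Z')$ satisfies
$|d(t)|\le eP^r_{t-n+1}*|d(n-1)|+e\int_{n-1}^tP^r_{t-s}*|F(s)|\,ds$, where
$$
F=f(u'+Z-Z')-f(u')+\call_r(Z-Z')+(\call_r-\call_{r'})u' .
$$

(iv) If $|u|\le M$ and $\xi(n,\cdot)\le M$ with $M\ge1$, then with
$C=C(\alpha)$,
$$
\|S^r_nu\|_{C^2(\R)}\le CM^C,\qquad
|S^r_nu-S^\infty_nu|\le CMr^{-2\alpha},
$$
and $G(n,x;n-1,y)\ge e^{-CM^2}P^r_1(x-y)$.

(v) For $z=(n,i)$ we have $\partial_{\lambda_z}S^r_nu\ge0$ on $\R$, and
$\partial_{\lambda_z}S^r_nu\ge c\sqrt\eps\,\calm_n(i)^{-2}$ on
$[i-1,i+1]$.
\end{lem}

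\begin{proof}
The function $d$ solves $\partial_td=\call_rd+Vd+F$, where $V\le1$ is a
difference quotient of $f$. The Feynman-Kac formula gives (i), (iii) and
uniqueness.

For (ii), fix $x_0$ and let $m=\calm_n(x_0)/C_0$. Then
$|Z|+|\call_rZ|\le C(m+|x-x_0|^\eta)$. Because of the cubic damping,
$$
C'\big((t-n+1)^{-1/2}+m+(1+|x-x_0|^2)^{\eta/2}\big)
$$
is a supersolution for $\pm(u-Z)$ if $C'=C'(\alpha)$ is large. This
proves (ii). Existence for bounded data follows from the contraction
principle and the maximum principle. The general case follows by
truncation, using (iii) and a time independent supersolution of growth
$|x|^{\alpha/2}$.

In (iv), a constant supersolution gives $|u(t)|\le CM$ on $[n-1,n]$. The
last two bounds then follow from (iii) and the Feynman-Kac formula. The
semigroup gains $\alpha$ derivatives in H\"older spaces at the integrable
cost $Ct^{-1/2}$, and $f$ is a polynomial. So finitely many applications
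of Duhamel's formula give the first bound.

Finally, $\partial_{\lambda_z}u$ solves the linearized equation with a
nonnegative source, which is at least $c\sqrt\eps$ on $[i-2,i+2]$. In the
Feynman-Kac formula we keep the times in $[n-\frac12,n]$ and the paths
which stay in this interval. There $f'(u)\ge-C\calm_n(i)^2$ by (ii), and
(v) follows.
\end{proof}

The next lemma describes the solution where the noise is small.

\begin{lem}\label{zero}
Suppose that at times $n-1$ and $n$ we have $\xi(\cdot,i')\le\delta$ for
$|i'-i|\le\ell_0$ and $\xi(\cdot,i')\le|i'-i|^\eta$ otherwise. Suppose
also that $|u(n-1)|\le\calm_{n-1}+1$, and $u(n-1,x)\ge\frac34$ for
$|x-i|\le\ell_0/4$. Then $u(t,x)\ge\frac23$ for $t\in[n-1,n]$ and
$|x-i|\le\ell_0/8$. Moreover, for $|x-i|\le1$,
$$
u(n,x)\ge\tfrac34+\ell_0^{-1},\qquad G(n,x;n-1,y)\le\Gamma_1(x-y),
$$
where $\Gamma_1$ is a deterministic function with $\Gamma_1\le C\omega$
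and $\int\Gamma_1\le\frac45$.
\end{lem}

\begin{proof}
For the lower bounds we may replace $u(n-1)$ by $\min(u(n-1),\frac34)$.
Apply Lemma \ref{sol}(iii) with $Z'=0$ and $u'$ the spatially constant
solution starting from $\frac34$, which is strictly increasing in time.
By \eqref{heat}, the error on $|x-i|\le\ell_0/8$ tends to zero as
$\delta\to0$ and $\ell_0\to\infty$. This proves the lower bounds.

Since $f'\le-\frac13$ on $[\frac23,\infty)$, we can take for $\Gamma_1$
the sum of $e^{-1/3}P_1^r$ and $e$ times the density at time $1$ of the
paths which have left $[-\ell_0/9,\ell_0/9]$. Its mass is at most
$\frac45$ for large $\ell_0$.
\end{proof}

By \cite{cab1}, there is a solution $\phi$ of
$\call_\infty\phi+f(\phi)=0$ with $\phi(\mp\infty)=\pm1$ and
$0<-\phi'\le C\omega$. Let $\caln_\kappa$ be the set of functions within
uniform distance $\kappa$ of a translate of $\phi$.

\begin{lem}\label{layer}
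There exist $\kappa\in(0,\frac1{100})$, $A>0$, integers $t_0,t_1$ and a
set $\calc\supset\caln_{4\kappa}$ with the following properties, valid
whenever $\xi\le\delta$ everywhere and $r\ge1/\delta$.

(i) Suppose $|u_0|\le2C_0+1$, $u_0\ge\frac34$ on $(-\infty,0]$,
$u_0\le-\frac34$ on $[2,\infty)$, and $|u_n-S^r_nu_{n-1}|\le\delta$ for
$n\ge1$. Then $u_n\in\caln_\kappa$ for $n\ge t_0$.

(ii) $S^r_n\calc\subset\calc$, and every solution with $u(0)\in\calc$
satisfies
\be\label{lay1}
\int G(t_1,x;0,y)\,dy\le-A\,\partial_xu(t_1,x)+\tfrac12 .
\ee
\end{lem}

\begin{proof}
We first consider the flow $\Phi_t$ with no noise and $r=\infty$. We have
$f'\le-\frac13$ outside $(-\frac23,\frac23)$, and $-\phi'$ is bounded
below where $|\phi|\le0.97$. Hence, for $A$ large and $0\le q\le0.3$, the
functions
\be\label{lay2}
\phi\big(x\pm Aq(1-e^{-t/4})\big)\mp qe^{-t/4}
\ee
are a subsolution and a supersolution, as in \cite{fif1}.

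Suppose $\phi(\cdot-a)-q\le u\le\phi(\cdot-b)+q$ with $0\le b-a\le H$.
We claim that $\Phi_tu$ approaches the translates of $\phi$, uniformly
over such $u$. By \eqref{lay2} we may assume, after enlarging $H$, that
$q$ is as small as we wish. Let $\bar u$ be $u$ truncated between the two
layers, so that $|\Phi_1u-\Phi_1\bar u|\le eq$. If $b-a\ge\kappa'>0$,
then one of the functions $\bar u-\phi(\cdot-a)$ and
$\phi(\cdot-b)-\bar u$, say the first, has integral at least
$c(\kappa',H)$ over $[a,a+1]$. By Lemma \ref{sol}(iv) and
$|\phi'|\le C\omega$,
$$
\Phi_1\bar u\ge\phi(\cdot-a)+c'\omega(\cdot-a)\ge\phi(\cdot-a-c''),
\qquad 0<c''=c''(\kappa',H)\le\kappa'.
$$
By \eqref{lay2}, the error $eq$ is reduced to $q$ in time $4$, while
$b-a$ grows by at most $2Aeq\le c''/2$. After finitely many repetitions
$b-a<\kappa'$, which proves the claim. The initial data in (i) satisfy
the assumption of the claim after a bounded time, by comparison with
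spatially constant solutions and Lemma \ref{sol}(i).

The function $-A(1-e^{-t/4})\phi'+e^{-t/4}$ is a supersolution of the
equation linearized at $\phi$. Choose $t_1$ with $e^{-t_1/4}\le\frac14$.
By Lemma \ref{sol}(iii), (iv) and interpolation between $C^0$ and $C^2$,
there is $\kappa_1>0$ such that \eqref{lay1} holds for
$u(0)\in\caln_{\kappa_1}$ and small $\delta$.

By \eqref{lay2}, we can choose $\kappa$ so that
$\Phi_t\caln_{4\kappa}\subset\caln_{\kappa_1/2}$ for all $t$. By the
claim, there is $t_0$ such that for $t\ge t_0$ the flow maps
$\caln_{4\kappa}$ and the data in (i) into $\caln_{\kappa/2}$. For small
$\delta$, the perturbed sequences stay within $\kappa/2$ of the flow for
a time $2t_0$. Restarting at multiples of $t_0$ gives (i). It also shows
that the set $\calc$ of all states reachable from $\caln_{4\kappa}$ by
the allowed maps $S^r_n$ lies in $\caln_{\kappa_1}$. This gives (ii).
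\end{proof}

\section{Bad sites and barriers}

All statements in this section hold for every noise path. Let
$$
\ell_{k+1}=\lceil\ell_k^\gamma\rceil,\qquad d_k=\ell_k^{\gamma'},\qquad
c_k=100^k\ell_0,\qquad \sigma_k=\lceil\ell_k/c_k\rceil ,
$$
and for $z=(n,i)$ let $Q(z,\ell)=[n-\ell,n]\times[i-\ell,i+\ell]$. We
shall define recursively sets $E_k\subset\Z^2$ of {\it $k$-bad} sites.
Given these sets, put
$$
D_k=\{z:\ Q(z,d_k)\cap E_k\ne\emptyset\},\qquad
D^k=\bigcup_{k'<k}D_{k'} .
$$
A sequence of functions $u=(u_n)$ is {\it $k$-plus} at $z=(n,i)$ if
$z\in D^k$ or $u_n\ge\frac34$ on $[i-1,i+1]$. It is {\it $k$-minus} at
$z$ if $-u$ is $k$-plus there. These properties are said to hold on a set
if they hold at all of its sites.

With a scale $R\ge R_0$ we associate the lengths and times
$$
r=R^{1+\vartheta},\quad T=R^{2\alpha+\vartheta},\quad L=R^\eta rT,\quad
\Lambda=R^{2\eta}T,\quad \tau=R^{3\eta},\quad w=R^{6\eta},
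$$
which like $R$ itself are rounded up to integers, and the small numbers
$$
h=R^{-2\alpha-\alpha\vartheta/4},\qquad
\nu=R^{-2\alpha-\alpha\vartheta/2},\qquad
h_0=R^{-2\alpha-\alpha\vartheta}.
$$
Let $j=j(R)$ be $0$ if $R\le\eps^{-1/\eta}$, and otherwise the least
integer with $\ell_j\ge R^\eta$, which is then positive. Let
$j'=j(R^{5\eta})\le j$. We have $\ell_j\le R^{2\eta}$, and
$c_k\le R^\eta$ whenever $\ell_k\le R$. We write $x\lesssim y$ if
$x\le R^{C\eta}y$ with $C$ depending only on $\alpha$. By the choice of
$\eta$, every such factor $R^{C\eta}$ that occurs below is at most
$R^{\alpha\vartheta/10}$.

\begin{defn}\label{barr}
Suppose $E_0,\dots,E_j$ have been defined. Let $B^\sharp$ be the noise of
spatial period $10L$ which agrees with $B$ for $|x|\le5L$. All objects in
this definition are computed from $B^\sharp$. A {\it control} is a
sequence $\beta_n\in\{0,1\}$ which vanishes unless $4\tau<n\le T-4\tau$.
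The {\it barrier} with control $\beta$ is given by $v_0\equiv-R$ and
\be\label{bar1}
v_n=S^r_nv_{n-1}-h_0+\beta_nh\one_{[-R,R]},\qquad1\le n\le T,
\ee
with the following correction at each time $\tau\le n\le2\tau$. We replace
$v_n$ by $\max(v_n,\frac34)$ on the intervals $[i-1,i+1]$ with $i\le-w$
and $(n,i)\notin D^j$, and by $\min(v_n,-\frac34)$ on $[-w+2,\infty)$.

Let $\calg$ be the event that $\xi^2\le\eta\ln R$ on $[1,T]\times\Z$ and
that $[2\ell_j,T]\times\Z$ contains no $k$-bad site with $j'\le k\le j$.
On $\calg$, the {\it displacement} $Y$ is the largest integer
$y\in[-\Lambda,\Lambda]$ such that $v$ is $j$-plus on
$[T-\ell_j,T]\times(-\infty,y]$. If there is no such $y$, or if $\calg$
fails, we set $Y=-\Lambda$.
\end{defn}

By translation we obtain barriers based at any site $(s,b)$. We write
$Y(s,b)$ for the displacement when the control equals $1$ at all allowed
times. A {\it run} of length $m\le4R$ starting at $(s,b_0)$ is the
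sequence $b_{l+1}=b_l+Y(s+lT,b_l)$, $0\le l<m$. It ends at time $s+mT$,
and its {\it deficit} is $m-(b_m-b_0)$. The symmetries $x\to-x$ and
$(u,B)\to(-u,-B)$ give four orientations of barriers and runs.

\begin{defn}\label{bad}
A site $z=(n,i)$ is $0$-bad if $\xi>\delta$ somewhere in $Q(z,\ell_0)$.
For $k\ge0$ let $R=\lceil\ell_k^{1+\vartheta}\rceil$ and
$Q=Q(z,\ell_{k+1})$. The site $z$ is $(k+1)$-bad if one of the following
holds.

(B1) $\xi^2>\eta\ln\ell_{k+1}$ somewhere in $Q$.

(B2) $Q$ contains two $k$-bad sites at distance more than $5\ell_k$, or
$R<R_0$ and $Q$ contains a $k$-bad site.

(B3) $R\ge R_0$, and for some $k'$ with $j(R)\le k'<k$ the box $Q$
contains at least $R^\eta$ sites of $E_{k'}$ at mutual distances more
than $5\ell_k$.

(B4) $R\ge R_0$, and a run of some orientation with deficit at least
$\ell_k$ starts in $Q$, later than a $k$-bad site of $Q$, and ends by
time $n$.
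\end{defn}

The recursion is well defined because $j(R)<k$ when $R\ge R_0$. By
\eqref{expo}, in that case
\be\label{sizes}
\Lambda\ll\ell_k,\qquad L+R\Lambda+c_kRT\ll d_k\ll\sigma_{k+1}.
\ee
By induction, the event $\{z\in E_k\}$ depends only on the noise in
$Q(z,2\ell_k)$, and it implies that $\xi>\delta$ somewhere in that box.
Likewise $Y(s,b)$ depends only on the noise in
$[s,s+T]\times[b-5L,b+5L]$. The sets $E_k$ are covariant under integer
translations and the two symmetries.

\begin{lem}\label{dens}
If $J$ is an interval of length at least $\ell_j$ and $\{n\}\times J$
contains no $j$-bad site, then at most $|J|/100$ sites of $\{n\}\times J$
belong to $D^j$.
\end{lem}

\begin{proof}
Give a site $z\in D^j$ the type $k$ if $k$ is the largest index below $j$
with $z\in D_k$. Then $z\notin E_{k+1}$. By (B2), two sites of type $k$
in $\{n\}\times J$ are either within $7d_k$ or more than $\ell_{k+1}/2$
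apart. So their number is at most $100|J|d_k/\ell_{k+1}$. The sum over
$k$ is at most $|J|/100$ for large $\ell_0$.
\end{proof}

We say that $u$ is a {\it $k$-supersolution} at $z=(n,i)$ if
$z\notin E_k$ and, for $n-\ell_k\le n'\le n$,
\be\label{tame}
\xi(n',i')\le2^{-k}|i'-i|^\eta\quad\text{for }|i'-i|>\ell_k,
\ee
\be\label{super}
|u_{n'}|\le\calm_{n'}+1\ \text{ on }\R,\qquad
u_{n'}\ge S^\infty_{n'}u_{n'-1}-\ell_k^{-1}\ \text{ on }[i-\ell_k,i+\ell_k].
\ee
Subsolutions are defined by symmetry. Note that
$(\eta\ln\ell_{k+1})^{1/2}\le2^{-k}\ell_k^\eta$. So by (B1), if
$z\notin E_{k+1}$, condition \eqref{tame} at level $k+1$ implies the same
condition at level $k$ throughout $Q(z,\ell_{k+1}/4)$. Hence a
$(k+1)$-supersolution at $z$ is a $k$-supersolution at every site of
$Q(z,\ell_{k+1}/4)\setminus E_k$.

We shall prove the following property for all $k$.

\medskip\noindent
$(P_k)$ {\it If $u$ is a $k$-supersolution at $z=(n,i)$ and is $k$-plus
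on
$$
\Sigma_k(z)=[n-2\sigma_k,n-\sigma_k]\times[i-\ell_k/4,i+\ell_k/4],
$$
then it is $k$-plus at $z$.}
\medskip

Iterating $(P_k)$ gives the {\it cone estimate}. If $u$ is $k$-plus on
$[s-2\sigma_k,s]\times[x_1,x_2]$ and is a $k$-supersolution on
$(s,n]\times[x_1,x_2]$, then it is $k$-plus at $(n,i)$ for
\be\label{cone}
x_1+\ell_k+c_k(n-s)\le i\le x_2-\ell_k-c_k(n-s).
\ee
Here $2\sigma_k\le\ell_k$.

On $\calg$ we have $\calm_n+1\le M:=C(1+(\eta\ln R)^{1/2})$, and
$e^{CM^2}\lesssim1$. Call $u$ a {\it near-solution} at scale $R$ if
$|u_n|\le\calm_n+1$ and $|u_n-S^r_nu_{n-1}|\le2h$, for the noise
$B^\sharp$. By Lemma \ref{sol}(iv), on $\calg$ a near-solution satisfies
\be\label{near}
|u_n-S^\infty_nu_{n-1}|\le R^{-2\alpha}.
\ee
After time $\tau$ it is therefore a $k$-supersolution and a
$k$-subsolution for $j'\le k\le j$. A barrier is a near-solution except
for its corrections, which raise it on the left and lower it on the
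right. So if $(P_j)$ holds, then on $\calg$,
\be\label{bar2}
\begin{array}{l}
\text{for $\tau\le n\le T$, a barrier is $j$-plus at $(n,i)$ if $i\le-w-c_jn$,}\\
\text{and $j$-minus at $(n,i)$ if $i\ge-w+c_jn$.}
\end{array}
\ee

The next lemma shows that a distant positive region supplies the force
$h$ in \eqref{bar1}.

\begin{lem}\label{comp}
Let $R\ge R_0$ and assume $(P_j)$. Let $u$ be a $j$-supersolution on
$(s,s+T]\times[b-2L,b+2L]$ with $u_n\ge S^\infty_nu_{n-1}-h_0/2$ there,
and let $u$ be $j$-plus on $[s-\ell_j,s]\times[b-2L,b]$. Consider a
barrier based at $(s,b)$. Suppose that whenever its control equals $1$ at
time $n$,
\be\label{harv}
\big|\{x\in[b+R,b+8R]:\ u_{n-1}(x)\ge0\}\big|\ge R/2 .
\ee
Then $u$ is $j$-plus on $[s+T-\ell_j,s+T]\times[b-L,b+Y]$.
\end{lem}

\begin{proof}
Let $(s,b)=(0,0)$. The cone estimate covers the sites in
$[-L,-\Lambda]$, so we may assume that $\calg$ holds. The sets $D^j$ for
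$B$ and $B^\sharp$ agree on $[\tau,T]\times[-4L,4L]$. It is therefore
enough to prove that $u_n\ge v_n$ on $J_n=[-L+nr,L-nr]$ for
$0\le n\le T$. This is true for $n=0$, since $|u_n|\le M$ on $[-2L,2L]$.

Assume it for $n-1$. Let $\tilde u=u_{n-1}$ on $J_{n-1}$ and
$\tilde u=\max(v_{n-1},0)$ elsewhere. Then $\tilde u\ge v_{n-1}$ and
$|\tilde u|\le M$. Write $S^\sharp$ for the map $S^r_n$ driven by
$B^\sharp$. The two noises agree on $[-4L,4L]$. By \eqref{tame}, both
noises and $u_{n-1}$ are bounded by $C(M+|x|^\eta)$. Hence Lemma
\ref{sol}(iii) and \eqref{heat} give
$|S^\infty_nu_{n-1}-S^\sharp\tilde u|\lesssim r^{-2\alpha}$ on $J_n$.
This error is less than $h_0/2$, and so
$$
u_n\ge S^\sharp\tilde u-h_0\ge S^\sharp v_{n-1}-h_0\quad\text{on }J_n .
$$
If $\beta_n=1$, then by \eqref{bar2}, \eqref{harv} and Lemma \ref{dens}
we have $\tilde u-v_{n-1}\ge\frac34$ on a subset of $[R,8R]$ of measure
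$R/4$. By Lemma \ref{sol}(iv) and \eqref{heat},
$$
S^\sharp\tilde u-S^\sharp v_{n-1}\ge ce^{-CM^2}R^{-2\alpha}\ge h
\quad\text{on }[-R,R].
$$
Finally, the corrections preserve the inequality, because $u$ is $j$-plus
on $[\tau,2\tau]\times[-L,-w]$ by the cone estimate.
\end{proof}

\begin{lem}\label{prop}
Property $(P_k)$ holds for every $k\ge0$.
\end{lem}

\begin{proof}
Property $(P_0)$ follows from Lemma \ref{zero}. Assume the property up to
level $k$. Let $u$ be a $(k+1)$-supersolution at $z=(n,i)$ which is
$(k+1)$-plus on $\Sigma=\Sigma_{k+1}(z)$. We may assume $z\notin D_k$,
and we shall show that $u$ is $k$-plus at $z$. Write $\ell=\ell_{k+1}$
and $Q=Q(z,\ell)$.

{\bf Step 1: reduction to one droplet.} Over a time $2\sigma_{k+1}$, the
loss in \eqref{cone} is at most $\ell/45$. If $Q$ contains no $k$-bad
site, then $D_k$ does not meet $\Sigma$, and the cone estimate applies.
Otherwise $R=\lceil\ell_k^{1+\vartheta}\rceil\ge R_0$, and all $k$-bad
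sites in $Q$ are within $5\ell_k$ of one of them, $(n_*,i_*)$. If
$|i_*-i|\ge\ell/10$, we use the cone estimate on
$[i-\ell/20,i+\ell/20]$. If $n_*\le n-\frac32\sigma_{k+1}$, we start it
from the last $2\sigma_k$ time units of $\Sigma$, which do not meet $D_k$
by \eqref{sizes}.

In the remaining case we start from the first $2\sigma_k$ time units of
$\Sigma$, and use the cone estimate up to time $n_*-6\ell_k$. After that
we use it separately on the two sides of $[i_*-6\ell_k,i_*+6\ell_k]$. Let
$I=[i-\ell/5,i+\ell/5]$. By \eqref{sizes}, until time $\min(n,n_*+5RT)$
the sequence $u$ is $k$-plus at all points of $I$ farther than $d_k$ from
$i_*$. Since $z\notin D_k$, this finishes the proof if $n\le n_*+5RT$. So
we assume $n>n_*+5RT$. It is then enough to show that $u$ is $k$-plus on
all of $I$ during $2\sigma_k$ consecutive time units between
$n_*+7\ell_k$ and $n_*+5RT$, because one more cone estimate reaches $z$.

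{\bf Step 2: erosion of the droplet.} Let $s_m=n_*+7\ell_k+mT$ for
$0\le m\le4R$. We construct integers $b_m\le i_*+R$ such that $u$ is
$k$-plus on the part of $I$ to the left of $b_m$ during
$[s_m-\ell_j,s_m]$. At the same time we construct the mirror objects on
the right of the droplet. By Step 1 we can take $b_0=i_*-R$, and this
choice is valid during $[s_0-\ell_k,s_0]$. We check inductively that
\be\label{ero}
b_m\ge\min(i_*-R+m,\ i_*+R)-R/2 .
\ee

Call the step $[s_m,s_{m+1}]$ {\it clean} if $Q$ contains no $k'$-bad
site, $j\le k'<k$, with time in $[s_m-2\ell_k,s_{m+1}]$. During a clean
step $u$ is a $j$-supersolution, $k$-plus means $j$-plus, and
$\ell^{-1}\le h_0/2$. By the mirror image of \eqref{ero} and the cone
estimate, $u$ is $j$-plus on $[i_*+3R,i_*+4R]$ throughout the step. So
\eqref{harv} holds by Lemma \ref{dens}. By Lemma \ref{comp} we can take
$$
b_{m+1}=\min\big(b_m+Y(s_m,b_m),\ i_*+R\big).
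$$
At intermediate times $u$ is $j$-plus to the left of $b_m-\Lambda$.
Suppose the steps from $m'$ to $m$ are clean. We apply the negation of
(B4) to the run which starts at the last visit to $i_*+R$, or at $m'$ if
there is no such visit. This gives
$$
b_m\ge\min(b_{m'}+m-m',\ i_*+R)-\ell_k .
$$

Across a block of steps which are not clean, of duration $t$, we use the
cone estimate at level $k$. Since $b_m$ increases by at most $\Lambda$ in
each step, the loss is at most
$\Lambda(\ell_k/T+2)+\ell_k+c_kt\lesssim\ell_k+t$. By the negation of
(B3), these steps are covered by at most $kR^\eta\lesssim1$ time
intervals of length $20\ell_k$. The total loss from all blocks, clean or
not, is therefore $\lesssim\ell_k$. This is less than $R/2$, and
\eqref{ero} follows.

For $m\ge2R$ the left and right regions overlap by at least $R$. Hence
$u$ is $k$-plus on $[s_{2R},s_{4R}]\times I$, which completes the proof.
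\end{proof}

\section{Uniform estimates of fronts}

From now on the noise is random. We need to measure events in a way which
tolerates the change of one Gaussian coordinate. For an event $A$ and a
site $z$, let $\chi_z(A)$ be the supremum of $e^{-\lambda^2/4}$ over
those $\lambda$ for which $A$ occurs when $\lambda_z$ is replaced by
$\lambda$, with $\sup\emptyset=0$. It is a universally measurable
function of the rest of the noise. Put
$$
\|A\|=\sup_z\E\chi_z(A),\qquad p_k=\|\{0\in E_k\}\| .
$$
Then $\|\cdot\|$ is subadditive and $P(A)\le\sqrt2\|A\|$. If $A$ and $A'$
depend on the noise in two boxes at distance more than $6$, then
$\lambda_z$ affects at most one of them, and
\be\label{prod}
\|A\cap A'\|\le\sqrt2\,\|A\|\,\|A'\| .
\ee
Changing $\lambda_z$ by $\lambda$ changes $\xi$ by at most
$C\sqrt\eps|\lambda|$. Thus \eqref{gauss} also holds with $\|\cdot\|$ in
place of $P$, and
\be\label{pk0}
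p_k\le C\ell_k^2e^{-c/\eps}.
\ee

This section proves the following estimate. Here $(\calf_n)$ is any
filtration to which the noise is adapted, with future increments
independent of the past.

\begin{prop}\label{step}
Let $R\ge R_0$, and suppose that $p_k\le\ell_k^{-2K}$ for all
$k\le j(R)$. Let $\beta$ be a control such that $\beta_n$ is
$\calf_{n-1}$-measurable, and let $N=\sum_n\beta_n$. Then
$$
\E Y\ge\nu\,(\E N-T/10),\qquad \E Y^2\le R^{2\alpha+2\vartheta}.
$$
\end{prop}

We use it through an elementary inequality. Let $Y_1,Y_2,\dots$ be
adapted variables with $|Y_l|\le2\Lambda$, conditional means at least
$50$, and conditional second moments at most $4R^{2\alpha+2\vartheta}$.
Since $e^{-x}\le1-x+x^2$ for $|x|\le1$, the sequence
$\exp(-R^{-2\alpha-2\vartheta}\sum_{l\le m}(Y_l-1))$ is a
supermartingale. Hence
\be\label{walk}
P\Big(\sum_{l\le m}(Y_l-1)\le-x\text{ for some }m\Big)
\le\exp(-xR^{-2\alpha-2\vartheta}).
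\ee

The proposition is proved by induction on the scale: if $j>0$, we assume
that it holds at the scale $R'=R^{5\eta}\ge R_0$. For the rest of this
section the noise is $B^\sharp$, and $S_n=S^r_n$. The words plus and
minus refer to level $j$. A sequence with $u_n=S_nu_{n-1}$ is called
{\it free}. The law of $B^\sharp$ is invariant under all real
translations and the two symmetries, and it agrees with that of $B$ on
boxes shorter than the period. The coordinates $\lambda_z$ are periodized
as well, and Lemma \ref{sol}(v) remains true.

Let $\calg_n\in\calf_n$ be the event that the conditions defining $\calg$
hold up to time $n$. We have
\be\label{tiny}
\|\calg^c\|\le\tfrac14\pi_R,\qquad\text{where }\pi_R=(\eps/R)^{200}.
\ee
Indeed, one period contains at most $R^3$ relevant sites. If $j'>0$, then
$1/\eps\le R$ and $p_k\le R^{-10K\eta^2}$ for $j'\le k\le j$. If $j'=0$,
then $R\le\eps^{-1/\eta^2}$ and we use \eqref{pk0}. The condition on
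$\xi$ is handled by \eqref{gauss}.

We say that $u$ is {\it separated at} $(a,y)$ at time $n$ if it is plus
at $(n,i)$ for $i\le a-y$ and minus for $i\ge a+y$. By the cone estimate,
on $\calg$:
\be\label{pers}
\begin{array}{l}
\text{a near-solution separated at $(a,w)$ during $[n-\ell_j,n]$}\\
\text{is separated at $(a,2w)$ until time $\min(n+10\tau,T)$.}
\end{array}
\ee
As in \eqref{bar2}, on $\calg$ every near-solution which continues a
barrier from time $2\tau$ is separated at $(0,2w)$ during
$[\tau,10\tau]$, and at $(0,\Lambda/2)$ during $[\tau,T]$.

Fix a smooth, odd and nondecreasing function $\Theta$ which equals $1$ on
$[\frac12,\infty)$. We measure the position of a front by
$$
X(u)=\frac12\int_{-R}^R\Theta\Big(\frac1\tau\int_{x-\tau/2}^{x+\tau/2}
\Theta(u(y))\,dy\Big)dx .
$$
This functional is nondecreasing, $|X|\le R$, and $X(-u(-\cdot))=-X(u)$.
By Lemma \ref{dens}, if $\calg$ holds and $u$ is separated at $(a,y)$ at
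a time $n\ge\tau$, with $|a|+y\le R/2$, then
\be\label{pos}
|X(u_n)-a|\le y+\tau,\qquad
X(u_n(\cdot-x))=X(u_n)+x\ \text{ for }|x|\le R/4 .
\ee

Let $v^-$ be the sequence which equals the barrier until time $4\tau$ and
is free afterwards. Let $v^+$ be the analogous sequence in the
orientation $u\to-u(-\cdot)$. By symmetry,
\be\label{symm}
\E X(v^+_t)=-\E X(v^-_t).
\ee
Put $\Delta=\max\{0,\E X(v^+_t):2\tau\le t\le T\}$, so that $\Delta\le R$.
We will show that $\Delta\lesssim1$. We begin by proving that fronts stay
narrow.

\begin{lem}\label{tight}
Let $u$ be $v^-$ or a barrier as in Proposition \ref{step}. For
$3\tau\le n\le T$ there are an $\calf_n$-measurable integer $a_n$ with
$|a_n|\le\frac34\Lambda$ and an event $\cala_n\in\calf_n$ such that
$\cala_n\subset\calg_n$, $P(\cala_n^c)\le\pi_R$, and on $\cala_n$ the
sequence $u$ is separated at $(a_n,w)$ during $[n-\ell_j,n]$. If $j=0$,
then also $u_n\in\caln_\kappa$ on $\calg_n$.
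\end{lem}

\begin{proof}
If $j=0$, take $\cala_n=\calg_n$. By Lemma \ref{layer}(i),
$u_n\in\caln_\kappa$ for $n\ge2\tau+t_0$. Let $a_n$ be the integer part
of the center of a layer which approximates $u_{n-\ell_0}$. Separation
follows by iterating Lemma \ref{zero}.

Let $j>0$, and mark by a prime the parameters of the scale $R'$. On
$\calg$, the notions of $j'$-plus and $j$-plus coincide after time
$\tau$. Let $s_m=3\tau+mT'$, $b_0=-w-R'$ and $\hat b_0=b_0+3R'$. By
\eqref{bar2}, during $[s_0-\ell_j,s_0]$ the sequence $u$ is plus to the
left of $b_0$ and minus to the right of $\hat b_0$.

Given $b_m$ and $\hat b_m$, start a barrier of scale $R'$ at $(s_m,b_m)$,
and one in the orientation $u\to-u(-\cdot)$ at $(s_m,\hat b_m)$. At each
allowed time $n$ we switch on exactly one of their controls. We choose
the first if $u_{n-1}\ge0$ on at least half of $[b_m+R',b_m+2R']$, and
the second otherwise. Let $Y_m,\hat Y_m$ be the displacements, and put
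$$
b_{m+1}=b_m+Y_m,\qquad
\hat b_{m+1}=\max(\hat b_m-\hat Y_m,\ b_{m+1}+3R').
$$
As long as $\hat b_m-b_m\le4R'$, condition \eqref{harv} holds for both
barriers. By \eqref{near}, Lemma \ref{comp} and the cone estimate, $u$
then remains plus to the left of $b_m$ and minus to the right of
$\hat b_m$ during $[s_m-\ell_{j'},s_m]$. In between, the same holds up to
an error $\Lambda'$.

By the induction hypothesis, the conditional mean of $Y_m+\hat Y_m$ is at
least $\nu'(T'-8\tau'-T'/5)\ge50$. If the gap exceeds $4R'$, the sum of
these variables since the gap last equaled $3R'$ is less than $-R'$. By
\eqref{walk}, this happens before time $T$ with probability at most
$T\exp(-R'^{\,1-2\alpha-2\vartheta})\le\pi_R/2$.

Let $\cala_n$ be the part of $\calg_n$ where this has not happened by
time $n$, and let $a_n=b_m$ for $s_m\le n<s_{m+1}$. The edges move by at
most $\Lambda'$ per step, so $u$ is separated at $(a_n,w)$ during
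$[n-\ell_j,n]$. In both cases $u$ is also separated at $(0,\Lambda/2)$,
which gives the bound for $a_n$ on $\cala_n$. Off $\cala_n$ we set
$a_n=0$.
\end{proof}

Fix a final time $t\le T$. For a bounded function $u$, let
$\Psi_s(u)=\E X(u_t)$, where $(u_n)$ is the free sequence with $u_s=u$.

\begin{lem}\label{sand}
Let $\tau\le s\le t$. Let $u$, an integer $a\in[-\Lambda,\Lambda]$ and an
event $\cala$ be $\calf_s$-measurable. Suppose that on $\cala\cap\calg$
we have $|u|\le R$, and the free sequence starting from $u$ is separated
at $(a,2w)$ during $[s,\min(s+2\tau,t)]$. Then on $\cala$,
$$
|\Psi_s(u)-a|\le\Delta+3w+2R\,P(\calg^c\mid\calf_s).
$$
\end{lem}

\begin{proof}
If $t\le s+2\tau$, this follows from \eqref{pos}. Otherwise let $\tilde v$
be the copy of $v^-$ based at $(s,a-w)$ and driven by the same noise
$B^\sharp$. It is raised only at sites where $(u_n)$ is at least
$\frac34$, so $\tilde v_n\le u_n$ on $\cala\cap\calg$. Given $a$, it
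depends only on the noise after time $s$. By \eqref{tiny}, \eqref{pos}
and \eqref{symm},
$\E(X(\tilde v_t)\mid\calf_s)\ge a-w-\Delta-1$. This gives the lower
bound for $\Psi_s(u)$. The upper bound follows in the same way from
$v^+$.
\end{proof}

Along a free solution, let $m_s(y)\ge0$ be the density of the derivative
of $X(u_t)$ with respect to $u(s)$, and put $g_s(u)=\sup_y\E m_s(y)$.
Since $m_t\le C\one_{[-2R,2R]}$, Lemma \ref{sol}(i) and \eqref{heat} give
\be\label{light}
m_s(y)\le C\exp\big(CT-(|y|-2R)/r\big).
\ee

\begin{lem}\label{grad}
We always have $g_s(u)\le CR/\sqrt\eps$. For $s\le t-2$ and any $a\in\R$,
\be\label{grad1}
g_s(u)\le C\eps^{-1/2}\big(\E|\Psi_{s+2}(u_{s+2})-a|^2\big)^{1/2}.
\ee
If $j=0$, $u\in\calc$ and $s\le t-\tau$, then $g_s(u)\le C$.
\end{lem}

\begin{proof}
By Lemma \ref{sol}(i),
$m_s(y)\le C\int_{s+1}^{s+2}\int m_{s'}(x)\omega(x-y)\,dx\,ds'$. Let
$\psi$ be the periodization of $\one_{[s+1,s+2]}\,\omega(\cdot-y)$. Its
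$L^2$ norm over a period is bounded, and
$\rho*\psi\ge c\,\omega(\cdot-y)$ on $[s+1,s+2]$. Hence
$m_s(y)\le C\eps^{-1/2}\partial_\psi X(u_t)$, where $\partial_\psi$ is
the derivative with respect to the noise in the direction $\psi$. By
Gaussian integration by parts,
$$
\E\,\partial_\psi X(u_t)=\E\big[X(u_t)B^\sharp(\psi)\big]
=\E\big[(\Psi_{s+2}(u_{s+2})-a)B^\sharp(\psi)\big],
$$
where $B^\sharp(\psi)$ is the Wiener integral over one period. This
proves \eqref{grad1} and the first assertion, which is trivial for
$s>t-2$. Together with \eqref{light}, it gives
$\E\int m_s\le R^4/\eps$.

Now let $j=0$ and $H_s=\sup_{u\in\calc}\E\int m_s$. By translation
invariance and the definition of $X$, for $u\in C^2_b(\R)$,
$$
\E\int m_s(y)(-\partial_yu)\,dy
=\frac d{dx}\Big|_{x=0}\E X(u_t(\cdot-x))\le1 .
$$
We use \eqref{lay1} when $\xi\le\delta$ during $[s,s+t_1]$, and the crude
bound otherwise. Since $R\le\eps^{-1/\eta}$, we get
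$$
H_s\le A+\tfrac12H_{s+t_1}+CLe^{-c/\eps}R^4/\eps
\le A+1+\tfrac12H_{s+t_1}.
$$
As $H_s\le CR$ for $s\ge t-t_1$, it follows that $H_s\le C$ for
$s\le t-\tau+1$. Finally $m_s(y)\le C\int m_{s+1}$, and
$u_{s+1}\in\calc$ except with probability $CLe^{-c/\eps}$. This gives the
last assertion.
\end{proof}

The following lemma is the central estimate. It says that a perturbation
at distance $y$ from the front acts on the front with weight $\omega(y)$.
We write $I_i=[i-\frac12,i+\frac12)$.

\begin{lem}\label{resp}
Let $4\tau\le n\le t-4\tau$. Let $u,\zeta$ be bounded
$\calf_n$-measurable functions with $|\zeta|\le R$. Let
$a\in[-\Lambda,\Lambda]$ be an $\calf_{n-\tau}$-measurable integer, and
let $\cala\in\calf_n$ with $P(\cala^c)\le2\pi_R$. Assume the following
for all $\theta\in[0,1]$.

(i) On $\cala$, we have $|\zeta|\le\bar\zeta(i-a)$ on $I_i$ for all $i$,
where $\bar\zeta:\Z\to[0,R]$ is deterministic. Moreover
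$|u+\theta\zeta|\le\calm_n+1$, and $u+\theta\zeta\in\calc$ if $j=0$.

(ii) On $\cala\cap\calg$, the free sequence starting from $u+\theta\zeta$
is separated at $(a,2w)$ during $[n,n+4\tau]$.

Then
$$
\E|\Psi_n(u+\zeta)-\Psi_n(u)|\lesssim
(1+\Delta)\sum_i\bar\zeta(i)\omega(i)+R^{-10}.
$$
\end{lem}

\begin{proof}
Fix $\theta$, and let $(u_s)$ be the free sequence starting from
$u+\theta\zeta$. It is enough to estimate $\E[\one_\cala\int m_n|\zeta|]$.

{\bf Step 1: first visit to the front.} We write $\int m_n|\zeta|$ as an
integral over paths $x_n,x_{n+1},\dots$ of products of the one-step
kernels $G(s,x_s;s-1,x_{s-1})$. We say that the path is at the site
$(s,i)$ if $x_s\in I_i$. We stop it at the first time $s>n$ at which
$|i-a|\le3w$, or at time $n+\tau$ if that is earlier. By \eqref{light},
the paths which visit a site with $|i|>L$ contribute at most $R^{-10}$.
Let $\varrho(s,i)$ be the mass in $I_i$ at time $s$ of the remaining
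paths which were not stopped before time $s$. It is $\calf_s$-measurable,
and so
\be\label{re1}
\E\Big[\one_\cala\int m_n|\zeta|\Big]\le R^{-10}
+\sum_{(s,i)}\E\big[\one_\cala\,g_s(u_s)\,\varrho(s,i)\,
\one_{\{|i-a|\le3w\text{ or }s=n+\tau\}}\big],
\ee
where $n<s\le n+\tau$ and $|i|\le L$. On $\cala$ we have
\be\label{re2}
g_s(u_s)\le\bar g+CR\eps^{-1/2}P(\calg^c\mid\calf_s)^{1/2},
\qquad \bar g\lesssim1+\Delta .
\ee
If $j>0$, this follows from \eqref{grad1} and Lemma \ref{sand}, because
then $1/\eps\le R^\eta$. If $j=0$, it follows from Lemma \ref{grad},
because $u_s\in\calc$ on $\cala\cap\calg_s$.

{\bf Step 2: integration over Gaussian coordinates.} For sites $z=(s,i)$
and $z'=(s',i')$ with $s\le s'$, let
$G(z',z)=\int_{I_{i'}}\int_{I_i}G(s',x;s,y)\,dy\,dx$, which means
$\one_{\{i=i'\}}$ if $s=s'$. Take sites $z_1,z_1',\dots,z_m,z_m'$ with
times $n<s_1\le s_1'<s_2\le\dots\le s_m'$, and write
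$\lambda_l=\lambda_{z_l}$. Let $A_1,\dots,A_m$ be events such that $A_l$
does not depend on $\lambda_{l'}$ for $l'\ne l$. With
$\E'=\E(\cdot\mid\calf_{n-\tau})$, we claim that
\be\label{re3}
\E'\prod_{l=1}^m\one_{A_l}G(z_l',z_l)\le(C\eps^{-1/2})^m
\Big(\E'\prod_{l=1}^m\chi_{z_l}(A_l)\Big)^{1/2}.
\ee

Let $F_l$ be the integral of $u_{s_l'}$ over the interval $I_{i_l'}$. By
Lemma \ref{sol}(v) and the positivity of $G$,
$$
G(z_l',z_l)\le C\eps^{-1/2}\calm_{s_l}(i_l)^2\,\partial_{\lambda_l}F_l,
\qquad\partial_{\lambda_l}F_l\ge0 .
$$
Let $H_l$ be the value of $\calm_{s_l}(i_l)+\calm_{s_l'}(i_l')$ when
$\lambda_l=0$. Then $\calm_{s_l}(i_l)$ and $|F_l|$ are at most
$CH_l(1+|\lambda_l|)$, by Lemma \ref{sol}(ii). Since
$\partial_{\lambda_l}F_l\ge0$, an integration by parts gives
$$
\int\one_{A_l}G(z_l',z_l)e^{-\lambda_l^2/2}d\lambda_l
\le\frac{CH_l^2}{\sqrt\eps}\chi_{z_l}(A_l)
\int(1+\lambda_l^2)e^{-\lambda_l^2/4}\partial_{\lambda_l}F_l\,d\lambda_l
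\le\frac{CH_l^3}{\sqrt\eps}\chi_{z_l}(A_l).
$$
The right-hand side depends on none of $\lambda_1,\dots,\lambda_m$, and
the factors with index less than $l$ do not depend on $\lambda_l$. So we
can integrate successively in $\lambda_m,\dots,\lambda_1$. The variables
$H_l$ depend on disjoint time intervals after time $n$, and hence
$\E'\prod H_l^6\le C^m$. Now \eqref{re3} follows from the Cauchy-Schwarz
inequality.

At time $n+1$ the density of the paths is at most $CR$. Thus \eqref{re3}
with $m=1$ and \eqref{tiny} give
\be\label{re4}
\E\varrho(s,i)\le CRL\eps^{-1/2},\qquad
\E\big[\one_{\calg^c}\varrho(s,i)\big]\le CRL\eps^{-1/2}\pi_R^{1/2}.
\ee

{\bf Step 3: decay away from the front.} Let
$\Gamma(s,i)=(1+s)^{-K/8}\omega(i)\one_{\{s\ge0\}}$ on $\Z^2$, so that
$\Gamma*\Gamma\le C\Gamma$. We prove that
\be\label{re5}
\E'\big[\one_{\cala\cap\calg}\,\varrho(s,i)\big]
\le C\sum_{i_0}\Gamma(s-n,i-i_0)\,\bar\zeta(i_0-a).
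\ee

Call a site $z$ {\it safe} if $Q(z,\ell_0)$ does not meet $D^j$. On
$\calg$, a safe site belongs to none of $E_0,\dots,E_j$, so it inherits
\eqref{tame} down to level $0$. By (ii) and Lemma \ref{zero}, on
$\cala\cap\calg$ the kernel of a step ending at a safe site with
$|i-a|>3w$ is at most $\Gamma_1$. The kernel of any step is at most
$C\omega$. One of $l$ steps must cover a fraction $1/l$ of the total
distance, and so $\Gamma_1^{*l}\le Cl^3(\frac45)^l\omega$. Therefore a
sequence of safe steps followed by one arbitrary step, leading from the
site $z'$ to the site $z$, has density at most $C\Gamma(z-z')$.

With each $k$-bad site $z\in[n-\ell_j,s]\times[-2L,2L]$, $k<j$, associate
the square $z+[-\ell_{k+1},\ell_{k+1}]^2$ and the event $\{z\in E_k\}$.
These squares cover the unsafe sites which a path can visit. Selecting
them greedily in order of decreasing size, we get a disjoint subfamily
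whose concentric triples still cover these sites.

Given a path, let $z_1$ be its first unsafe site with time in $(n,s)$.
Let $Q_1$ be the selected square which contains $z_1$, if there is one.
Otherwise let $Q_1$ be any selected square whose triple contains $z_1$.
Let $z_1'$ be the last site of the path in this triple before time $s$.
Repeat the construction after $z_1'$ to obtain $z_2,Q_2,z_2'$, and so on.
The squares $Q_1,\dots,Q_m$ are distinct, and hence disjoint. Let $A_l$
be the event of $Q_l$, and $k_l$ its level. If $A_l$ depends on
$\lambda_{z_{l'}}$, then $z_{l'}\in Q_l$, and our rule forces $l'=l$.

We bound the part of the path between $z_l$ and $z_l'$ by $G(z_l',z_l)$,
and the other parts by $C\Gamma$. Then we sum over all deterministic
choices of sites and disjoint squares with the properties just listed,
keeping the indicators of the events $A_l$. For each choice, the
variables $\chi_{z_l}(A_l)$ are independent of one another and of
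$\calf_{n-\tau}$. So the right-hand side of \eqref{re3} is at most
$\prod_lC\eps^{-1/2}p_{k_l}^{1/2}$. A given site lies in the triples of
at most $C\ell_{k+1}^2$ squares of level $k$. We obtain \eqref{re5} with
$\Gamma$ replaced by $\Gamma*\sum_{m\ge0}(q*\Gamma)^{*m}$, where
$$
q(s,i)=C\eps^{-1/2}\sum_{k<j}\ell_{k+1}^2\,p_k^{1/2}\,
\one_{\{0\le s\le6\ell_{k+1},\ |i|\le6\ell_{k+1}\}} .
$$
By \eqref{pk0} and the hypothesis of Proposition \ref{step},
$p_k\le Ce^{-c/\eps}\ell_k^{1-K}$. Hence
$q\le C\eps^{-1/2}e^{-c/\eps}\Gamma$. For small $\eps$ the series is at
most $C\Gamma$, which proves \eqref{re5}.

{\bf Step 4: conclusion.} Insert \eqref{re2} into \eqref{re1}. By
\eqref{re4} and the Cauchy-Schwarz inequality,
$$
\E\big[P(\calg^c\mid\calf_s)^{1/2}\varrho(s,i)\big]
\le CRL\eps^{-1/2}\pi_R^{1/4}.
$$
So all terms involving $\calg^c$ add up to at most $R^{-10}$. For the
other terms we use \eqref{re5}, recalling that $a$ is
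$\calf_{n-\tau}$-measurable. Those with $s=n+\tau$ contribute at most
$C\bar gLR\tau^{-K/8}\le R^{-10}$. Those with $|i-a|\le3w$ contribute at
most $C\bar gw^3\sum_i\bar\zeta(i)\omega(i)$.
\end{proof}

{\bf Proof of Proposition \ref{step}.}

{\bf Step 1: a free front has no drift.} We show that $\Delta\lesssim1$.
For $t\le9\tau$ we have $\E X(v_t^+)\le4w$ by \eqref{pos}. Let $t>9\tau$
and $n=5\tau$. Take an integer $b$ with $4w\le b\le\Lambda/2$, and let
$\tilde v$ be the copy of $v^-$ based at $(0,2b)$ and driven by
$B^\sharp$. Put
$$
\zeta=(v^+_n-\tilde v_n)_+\one_{\calg_n},\qquad
\zeta_1=\zeta\one_{[b,\infty)},\qquad\zeta_2=\zeta\one_{(-\infty,b)} .
$$
On $\calg_n$ we have $v^+_n-\zeta_1\le\tilde v_n+\zeta_2$, and therefore
\be\label{st1}
\Psi_n(v^+_n-\zeta_1)\le\Psi_n(\tilde v_n+\zeta_2).
\ee

Lemma \ref{resp} applies to the pair $(v_n^+,-\zeta_1)$ with $a=0$,
$\cala=\calg_n$ and $\bar\zeta(i)=2M\one_{\{|i|\ge b\}}$. Indeed, the
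perturbed functions take values between those of $v_n^+$ and
$\tilde v_n$. Lowering preserves the minus region, and the cone estimate
on the left is unaffected because $\zeta_1$ vanishes there. If $j=0$,
then $v_n^+$ and $\tilde v_n$ are within $\kappa$ of two ordered layers.
So $\zeta\le2\kappa$, and the perturbed functions lie in
$\caln_{4\kappa}\subset\calc$. In the same way the lemma applies to
$(\tilde v_n,\zeta_2)$ with $a=2b$.

Taking expectations in \eqref{st1}, we get
$$
\E X(v_t^+)\le\E X(\tilde v_t)+R^{C\eta}(1+\Delta)b^{-2\alpha}+1 .
$$
By \eqref{pos} and \eqref{symm},
$\E X(\tilde v_t)\le2b-\E X(v_t^+)+1$. Choose $b\lesssim1$ so that
$R^{C\eta}b^{-2\alpha}\le1$. Maximizing over $t$ gives
$2\Delta\le2b+\Delta+3$, and thus $\Delta\lesssim1$.

{\bf Step 2: the drift of a barrier.} From now on $t=T$. Let $v$ be the
barrier, with $a_n$ and $\cala_n$ from Lemma \ref{tight}. Fix
$4\tau<n\le T-4\tau$ and let $V=S_nv_{n-1}$. Then
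$\E\Psi_n(V)=\E\Psi_{n-1}(v_{n-1})$.

On $\calg_n$ we have $|\partial_xV|\le CM^C\le h/\nu$, and so
$V+h\ge V(\cdot-\nu)$. Let $u$ be the free sequence starting from $V$ at
time $n$. By translation invariance, on $\calg_n$,
$$
\Psi_n(V+h)\ge\Psi_n(V(\cdot-\nu))
=\E\big(X(u_T(\cdot-\nu))\mid\calf_n\big).
$$
On $\calg$ the sequence $u$ is separated at $(0,\Lambda/2)$ at time $T$.
So \eqref{tiny} and \eqref{pos} yield
\be\label{st2}
\E\Psi_n(V+\beta_nh)\ge\E\Psi_n(V)+\nu\,\E\beta_n-R^{-10}.
\ee
Next, $v_n=V+\beta_nh+\zeta$ with
$\zeta=-h_0-\beta_nh\one_{\{|x|>R\}}$. By \eqref{pers}, Lemma \ref{resp}
applies with $a=a_{n-\tau}$, $\cala=\cala_{n-\tau}\cap\calg_n$ and
$\bar\zeta(i)=h_0+h\one_{\{|i|\ge R/2\}}$. With Step 1, it gives
\be\label{st3}
\E|\Psi_n(v_n)-\Psi_n(V+\beta_nh)|\lesssim h_0+hR^{-2\alpha},
\ee
so the left-hand side is at most $\nu/40$.

At the initial end, $\E\Psi_{4\tau}(v_{4\tau})=\E X(v_T^-)\ge-\Delta$. At
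the other end, let $n=T-4\tau$. By \eqref{pers}, \eqref{pos} and Lemmas
\ref{dens} and \ref{sand},
\be\label{st4}
\E|\Psi_n(v_n)-a_n|^2+\E|X(v_T)-a_n|^2+\E|Y-a_n|^2\lesssim1 .
\ee
Summing \eqref{st2} and \eqref{st3}, we find
$\E Y\ge\nu\E N-\nu T/20-R^{C\eta}$. Since $\nu T\ge R^{\vartheta/2}$,
this proves the first estimate.

{\bf Step 3: the second moment.} The sequence $\Psi_n(v_n^-)$,
$4\tau\le n\le T$, is a martingale with final value $X(v^-_T)$. By Lemmas
\ref{tight} and \ref{sand}, its values at times $n$ and $n+1$ are both
within $\lesssim1$, in $L^2$, of the position of the front of $v^-$ at
time $n$. Its initial value is $\lesssim1$ in $L^2$. Hence
$\E X(v_T^-)^2\lesssim T$.

Let $v^0$ and $v^1$ be the barriers with the smallest and the largest
control. Apply Lemma \ref{resp} to them at each time, with
$\bar\zeta=2h$, and use \eqref{st4}. This gives
$|\E X(v^l_T)-\E X(v^-_T)|\lesssim hT$ for $l=0,1$. Since
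$v^0\le v\le v^1$ and $v^0\le v^-$, it follows that
$\E|X(v_T)-X(v_T^-)|\lesssim hT$. On $\calg$ this difference is at most
$2\Lambda$. Together with \eqref{st4}, we obtain
$$
\E Y^2\lesssim T+\Lambda hT\lesssim R^{2\alpha+2\vartheta-\alpha\vartheta/4},
$$
which proves the second estimate. \qed

\section{Phase transition of reaction-diffusion equations}

We now show that the state $1$ survives for all time, and then construct
the two invariant measures. Throughout, $W$ is given by \eqref{intr2}.

\begin{thm}\label{main}
Let $0<\alpha<\frac12$. There exist $\eps_0>0$ and $c>0$, depending only
on $\alpha$ and $\rho$, such that for every $\eps\in(0,\eps_0]$ the
solution of \eqref{intr1} with $u(0)\equiv1$ satisfies
$$
P\big(u(t,x)\ge\tfrac23\big)\ge1-e^{-c/\eps}
\qquad\text{for all }t\ge0\text{ and }x\in\R .
$$
\end{thm}

It remains to close the induction on the probabilities of bad sites. Let
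$B^0$ be the noise which agrees with $B$ at positive times and vanishes
at negative times. Let $p_k^0=\sup_zP(z\in E_k)$ for the noise $B^0$.

\begin{lem}\label{pk}
For all $k\ge0$, both $p_k$ and $p_k^0$ are at most
$\min(\ell_k^{-2K},\,C\ell_k^2e^{-c/\eps})$.
\end{lem}

\begin{proof}
The second bound is \eqref{pk0}, whose proof also applies to $p_k^0$. For
small $\eps$, it implies the first bound at level $0$ and at the finitely
many levels $k+1$ for which $R=\lceil\ell_k^{1+\vartheta}\rceil<R_0$.
Suppose now that $R\ge R_0$ and that the first bound holds up to level
$k$. We estimate $\|\cdot\|$ for the four events in Definition \ref{bad}.

By \eqref{gauss}, (B1) contributes at most
$C\ell_{k+1}^{2-c\eta/\eps}$. By \eqref{prod}, (B2) contributes at most
$C\ell_{k+1}^4\ell_k^{-4K}$.

In (B3), a given coordinate $\lambda_z$ affects at most one of the bad
sites, and the others are independent. For $j\le k'<k$ we have
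$C\ell_{k+1}^2p_{k'}\le e^{-1}$. This follows from $\ell_{k'}\ge R^\eta$
if $j>0$, and from \eqref{pk0} and $R\le\eps^{-1/\eta}$ if $j=0$. So (B3)
contributes at most $k\exp(1-R^\eta)$.

In (B4), a change of $\lambda_z$ affects at most one step of a run.
Suppose the changed noise has a run with deficit at least $\ell_k$. Since
$\Lambda\ll\ell_k$, the part before or the part after that step is a run
of the original noise with deficit at least $\ell_k/3$. The steps of a
run are independent and identically distributed. By Proposition
\ref{step}, their mean is at least $\nu(T-8\tau-T/10)\ge50$. By
\eqref{walk} and \eqref{expo}, (B4) contributes at most
$$
C\ell_{k+1}^2\exp\big(-\tfrac13\ell_kR^{-2\alpha-2\vartheta}\big)
\le\exp(-R^\vartheta).
$$

Since $\gamma<2$ and $K$ is large, the sum of the four contributions is
at most $\ell_{k+1}^{-2K}$. The same recursion, with probabilities in
place of $\|\cdot\|$, applies to $B^0$. Indeed, all bad sites of $B^0$
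have positive time, so the runs in (B4) use only the noise $B$.
\end{proof}

{\bf Proof of Theorem \ref{main}.} Put $u_n=u(n)$ for $n\ge0$ and
$u_n\equiv1$ for $n<0$. For the noise $B^0$ we have
$u_n=S^\infty_nu_{n-1}$ and $|u_n|\le\calm_n$ for all $n\in\Z$.

Fix a site $z=(n,i)$. For large $k$ we have $\sigma_k\ge n$, so
$u\equiv1$ on $\Sigma_k(z)$. Moreover, $u$ is a $k$-supersolution at $z$
unless $z\in E_k$ or \eqref{tame} fails. By Lemma \ref{pk} and
\eqref{gauss}, the probability of these exceptions tends to zero as
$k\to\infty$. By Lemma \ref{prop}, almost surely $u$ is $k$-plus at $z$
for some $k$. Consequently,
$$
P\Big(\min_{[i-1,i+1]}u_n<\tfrac34\Big)\le\sum_{k\ge0}P(z\in D_k)
\le\sum_{k\ge0}Cd_k^2\,\ell_k^{1-K}e^{-c/\eps}\le Ce^{-c/\eps},
$$
uniformly in $z$. Together with \eqref{gauss}, this shows that the
hypotheses of Lemma \ref{zero} hold at any given site with probability at
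least $1-Ce^{-c/\eps}$. That lemma gives the assertion at all real times,
after decreasing $c$ and $\eps_0$. \qed

\medskip

Finally, we turn to invariant measures. Let $\mathcal X$ be the separable
Banach space of continuous functions with $u(x)=o(|x|^{\alpha/2})$ as
$|x|\to\infty$, with norm $\sup_x(1+|x|)^{-\alpha/2}|u(x)|$.

\begin{thm}\label{main1}
Let $0<\alpha<\frac12$ and $0<\eps\le\eps_0$. Then \eqref{intr1} has two
distinct invariant probability measures $\mu^+$ and $\mu^-$ on
$\mathcal X$. They are invariant under spatial translations, they are
exchanged by $u\to-u$, and
$$
\mu^\pm\big(\pm u(x)\ge\tfrac23\big)\ge1-e^{-c/\eps}
\qquad\text{for all }x\in\R .
$$
\end{thm}

\begin{proof}
By Lemma \ref{sol}(iii), the solution is Lipschitz continuous in its
initial value in $\mathcal X$. So \eqref{intr1} defines a Feller
semigroup. Let $u(0)\equiv1$ and $t\ge1$. By Lemma \ref{sol}(ii), applied
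on $[t-1,t]$, the supremum of $(1+|x|)^{-\eta}|u(s,x)|$ over $x\in\R$ and
$s\in[t-\frac12,t]$ is bounded in probability, uniformly in $t$. By
Duhamel's formula on $[t-\frac12,t]$, the same is true of the $C^\alpha$
norm of $u(t)$ on each bounded interval. Since $\eta<\alpha/2$, the laws
of $u(t)$, $t\ge1$, are tight in $\mathcal X$.

By the Krylov-Bogolyubov theorem, a weak limit point $\mu^+$ of their
time averages is invariant. It is translation invariant because each of
these laws is. The set $\{u(x)\ge\frac23\}$ is closed, so the bound of
Theorem \ref{main} passes to $\mu^+$. By symmetry, the image $\mu^-$ of
$\mu^+$ under $u\to-u$ is also invariant. The two measures differ because
$e^{-c/\eps}<\frac12$ for $\eps\le\eps_0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{blu1} R.M. Blumenthal and R.K. Getoor, Some theorems on stable
processes, {\it Trans. Amer. Math. Soc.} {\bf 95} (1960), 263-273.

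\bibitem{bra1} M. Bramson and L. Gray, A useful renormalization argument,
in {\it Random Walks, Brownian Motion, and Interacting Particle Systems},
Birkh\"auser, Boston, 1991, 113-152.

\bibitem{bdp1} S. Brassesco, A. De Masi and E. Presutti, Brownian
fluctuations of the interface in the $D=1$ Ginzburg-Landau equation with
noise, {\it Ann. Inst. H. Poincar\'e Probab. Statist.} {\bf 31} (1995),
81-118.

\bibitem{cab1} X. Cabr\'e and Y. Sire, Nonlinear equations for fractional
Laplacians II: existence, uniqueness, and qualitative properties of
solutions, {\it Trans. Amer. Math. Soc.} {\bf 367} (2015), 911-941.

\bibitem{cha1} A. Chandra, T.S. Gunaratnam and H. Weber, Phase
transitions for $\phi^4_3$, {\it Comm. Math. Phys.} {\bf 392} (2022),
691-782.

\bibitem{che1} X. Chen, Existence, uniqueness, and asymptotic stability
of traveling waves in nonlocal evolution equations, {\it Adv.
Differential Equations} {\bf 2} (1997), 125-160.

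\bibitem{dys1} F.J. Dyson, Existence of a phase-transition in a
one-dimensional Ising ferromagnet, {\it Comm. Math. Phys.} {\bf 12}
(1969), 91-107.

\bibitem{far1} W.G. Faris and G. Jona-Lasinio, Large fluctuations for a
nonlinear heat equation with noise, {\it J. Phys. A} {\bf 15} (1982),
3025-3055.

\bibitem{fif1} P.C. Fife and J.B. McLeod, The approach of solutions of
nonlinear diffusion equations to travelling front solutions, {\it Arch.
Rational Mech. Anal.} {\bf 65} (1977), 335-361.

\bibitem{fre1} M.I. Freidlin and A.D. Wentzell, {\it Random Perturbations
of Dynamical Systems}, third edition, Springer, Heidelberg, 2012.

\bibitem{fro1} J. Fr\"ohlich and T. Spencer, The phase transition in the
one-dimensional Ising model with $1/r^2$ interaction energy, {\it Comm.
Math. Phys.} {\bf 84} (1982), 87-101.

\bibitem{fun1} T. Funaki, The scaling limit for a stochastic PDE and the
separation of phases, {\it Probab. Theory Related Fields} {\bf 102}
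(1995), 221-288.

\bibitem{gac1} P. G\'acs, Reliable cellular automata with
self-organization, {\it J. Stat. Phys.} {\bf 103} (2001), 45-267.

\bibitem{gli1} J. Glimm, A. Jaffe and T. Spencer, Phase transitions for
$\phi^4_2$ quantum fields, {\it Comm. Math. Phys.} {\bf 45} (1975),
203-216.

\bibitem{gra1} L. Gray, The positive rates problem for attractive nearest
neighbor spin systems on $\Z$, {\it Z. Wahrsch. Verw. Gebiete} {\bf 61}
(1982), 389-404.

\bibitem{lig1} T.M. Liggett, {\it Interacting Particle Systems},
Springer, New York, 1985.

\bibitem{mar1} D. Martirosyan, Large deviations for stationary measures
of stochastic nonlinear wave equations with smooth white noise, {\it
Comm. Pure Appl. Math.} {\bf 70} (2017), 1754-1797.

\bibitem{sal1} M. Salins and K. Spiliopoulos, Metastability and exit
problems for systems of stochastic reaction-diffusion equations, {\it
Ann. Probab.} {\bf 49} (2021), 2317-2370.

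\bibitem{too1} A.L. Toom, Stable and attractive trajectories in
multicomponent systems, in {\it Multicomponent Random Systems}, Dekker,
New York, 1980, 549-575.

\bibitem{wan1} B. Wang, Uniform large deviation principles of fractional
reaction-diffusion equations driven by superlinear multiplicative noise
on $\R^n$, arXiv:2406.08722, 2024.

\bibitem{wan2} B. Wang, Large deviations of invariant measures of
stochastic reaction-diffusion equations on unbounded domains, {\it J.
Stat. Phys.} {\bf 191} (2024).

\bibitem{wan3} B. Wang and L. Yang, Large deviations of invariant
measures of fractional reaction-diffusion equations driven by
multiplicative noise on $\R^n$, arXiv:2610.17491, 2026.

\end{thebibliography}

\end{document}
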